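\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\udim}{\operatorname{\underline{dim}}}

\begin{document}
\title[Morita equivalence of Leavitt path algebras]{Morita equivalence of Leavitt path algebras and the Cartan determinant}
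\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{16S88, 16D90, 16E10, 46L35}

\keywords{Leavitt path algebras, Morita equivalence, Cuntz splice, Cartan determinant, graph $C^*$-algebras}

\begin{abstract}
For finite graphs that satisfy Condition~(L) and have no sinks or sources, we prove that every linear Morita equivalence of Leavitt path algebras lifts to a Morita context of path algebras. No compatibility with the grading, the involution, or the diagonal is assumed. We deduce that, over any field, the algebraic Kirchberg-Phillips question has a positive answer if and only if $L_2 \cong L_{2-}$, and that a positive answer would disprove the Cartan determinant conjecture. We also obtain finite graphs with isomorphic $C^*$-algebras whose Leavitt path algebras are not Morita equivalent over any nonzero commutative ring.
\end{abstract}

\maketitle

\section{Introduction}

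In \cite{AALP} Abrams, \'Anh, Louly, and Pardo asked whether a purely infinite simple Leavitt path algebra $L_K(E)$ of a finite graph is determined by its $K_0$-group and the class of its unit, as the graph $C^*$-algebra $C^*(E)$ is \cite{Ror}. This is now called the \emph{algebraic Kirchberg-Phillips question}. By \cite{ALPS} the answer is positive for graphs with the same value of $d(E) := \det(\sI - \sA_E)$, where $\sA_E$ is the adjacency matrix. Since $K_0$ determines $|d(E)|$, what remains is to understand the sign. The standard test case is the Leavitt algebra $L_2$ and its Cuntz splice $L_{2-}$. A related question, which goes back to \cite{AT} and is recorded as open in \cite{ERRS2}, is whether $L_\C(E)$ and $L_\C(F)$ are isomorphic (or Morita equivalent) exactly when $C^*(E)$ and $C^*(F)$ are.

The difficulty in both questions is that an abstract isomorphism has no visible relationship with the graphs. The known rigidity theorems assume that some further structure is preserved, such as the involution on $L_\Z(E)$ in \cite{JS} or the grading in the recent work of Bilich and Dor-On \cite{BD}.

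In this paper we show that a large part of the structure is preserved automatically. Let $E$ and $F$ be finite graphs that satisfy Condition~(L) and have no sinks or sources. Our Boundedness Theorem (Theorem~\ref{bounded-thm}) says that the span of the real paths is intrinsic to $L_K(E)$, up to a finitely generated error. From it we obtain the Lifting Theorem (Theorem~\ref{lifting-thm}): every $K$-linear Morita equivalence between $L_K(E)$ and $L_K(F)$ comes from a Morita context between the path algebras whose trace ideals contain all sufficiently long paths. We give three applications.

The first is a negative answer to the question about $C^*$-algebras. We show in Theorem~\ref{counter-thm} and Corollary~\ref{counter-cor} that there are finite graphs with isomorphic $C^*$-algebras whose Leavitt path algebras are not Morita equivalent. This holds over $\C$, and in fact over every nonzero commutative coefficient ring in the sense of \cite{Tom}. Thus the converses of both Abrams-Tomforde conjectures fail for finite graphs.

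The second application concerns the sign. From a Morita equivalence we construct a finite-dimensional $K$-algebra $C$ of finite global dimension with
$$d(E) = d(F) \cdot (\text{the Cartan determinant of } C),$$
see Theorem~\ref{Cartan-thm}. The Cartan determinant conjecture predicts that the last factor is always $1$. Hence an isomorphism $L_2 \cong L_{2-}$ would disprove that conjecture. If the conjecture holds, then $(K_0, [1], d)$ is a complete isomorphism invariant for purely infinite simple Leavitt path algebras of finite graphs.

The third application is that the test case decides the whole question. We prove in Theorem~\ref{dichotomy-thm} that for each field there are only two possibilities. Either $L_2 \cong L_{2-}$ and the algebraic Kirchberg-Phillips question has a positive answer, or $d$ is a Morita invariant of all purely infinite simple Leavitt path algebras of finite graphs. We do not determine which possibility occurs. The algebraic Kirchberg-Phillips question is therefore not settled here, although its negative answer is reduced to the Cartan determinant conjecture.

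We fix notation and reduce from commutative rings to fields in \S\ref{prelim-sec}. The Boundedness Theorem is proved in \S\ref{bounded-sec} and the Lifting Theorem in \S\ref{lifting-sec}. The three applications occupy \S\ref{Cstar-sec}, \S\ref{Cartan-sec}, and \S\ref{dichotomy-sec}, and we end by discussing how the classification depends on the field.

\section{Preliminaries} \label{prelim-sec}

All graphs are finite, $K$ is a field, and $R$ is a nonzero commutative ring with unit. We use the conventions of \cite{Tom}. Thus a path $e_1 \ldots e_n$ has $r(e_i) = s(e_{i+1})$, and in $L_R(E)$ we have $e^*f = \delta_{e,f} r(e)$, and $v = \sum_{s(e)=v} ee^*$ when $v$ is not a sink. Condition~(L) says that every closed path has an exit. We let $\sA_E(v,w)$ be the number of edges from $v$ to $w$, and we put $d(E) := \det(\sI - \sA_E)$.

\subsection{$K$-theory and classification}

By \cite[Theorem~3.5]{AMP}, every finitely generated projective right $L_K(E)$-module is a direct sum of modules $vL_K(E)$. Moreover, $K_0(L_K(E))$ is presented by generators $[v]$ and relations $[v] = \sum_{s(e)=v} [r(e)]$ at the vertices that are not sinks. If $E$ has no sinks, this group has order $|d(E)|$ when $d(E) \neq 0$ and is infinite otherwise.

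We call a graph \emph{irreducible} if it is strongly connected, has an edge, and is not a single cycle. If $L_K(E)$ is purely infinite simple, then repeatedly deleting sources turns $E$ into an irreducible graph. This changes neither $d(E)$ nor the Morita equivalence class of $L_K(E)$; see \cite[\S 1]{ALPS}.

\begin{theorem}[{\cite[Theorems~1.25 and 2.5]{ALPS}}] \label{ALPS-thm}
Suppose that $L_K(E)$ and $L_K(F)$ are purely infinite simple.
\begin{enumerate}
\item If their $K_0$-groups are isomorphic and $d(E) = d(F)$, then they are Morita equivalent.
\item If they are Morita equivalent and some isomorphism of their $K_0$-groups preserves the class of the unit, then they are isomorphic as rings.
\end{enumerate}
\end{theorem}

\begin{example}
The algebras $L_2$ and $L_{2-}$ are the Leavitt path algebras of the graphs with adjacency matrices
$$\begin{pmatrix} 2 \end{pmatrix} \qquad \text{and} \qquad \begin{pmatrix} 2&1&0 \\ 1&1&1 \\ 0&1&1 \end{pmatrix}.$$
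Both have $K_0 = 0$, and the values of $d$ are $-1$ and $1$, respectively.
\end{example}

\subsection{Path algebras}

The paths of $E$ are linearly independent in $L_R(E)$ \cite[Proposition~4.9]{Tom}. Throughout the paper, $A \subseteq L_K(E)$ denotes their span, which is the path algebra of $E$, and $\fa$ denotes the ideal of $A$ spanned by the paths of positive length. The corresponding objects for $F$ are $\fb \subseteq B \subseteq L_K(F)$.

Every submodule of a free right $A$-module is isomorphic to a direct sum of modules $vA$ with $v \in E^0$, and likewise on the left \cite{Gre}. If $X \cong \bigoplus_v (vA)^{x_v}$ is finitely generated, we write $[X]$ for the row vector $(x_v)$. A finite-dimensional right $A$-module $D$ is \emph{nilpotent} if $D\fa^n = 0$ for some $n$, and we put $\udim D := (\dim Dv)_v$. The composition factors of such a module have the form $vA/v\fa$, and $v\fa \cong \bigoplus_{s(e)=v} r(e)A$. Therefore
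\begin{equation} \label{colength-eq}
[X] - [X'] = \udim (X/X') \, (\sI - \sA_E)
\end{equation}
whenever $X' \subseteq X$ are finitely generated projective and $X/X'$ is nilpotent.

\begin{lemma} \label{path-lem}
Let $E$ be a graph with no sinks, and let $L := L_K(E)$.
\begin{enumerate}
\item We have $\fa^n L = L$ for all $n$. Hence, if $x$ lies in a right $L$-module or in a projective right $A$-module and $x\fa^n = 0$, then $x = 0$. If $E$ has no sources, then also $L\fa^n = L$.
\item If $W \subseteq L$ is finite-dimensional, then $W\fa^n \subseteq \fa$ for all large $n$.
\item A right ideal $I$ of $A$ with $IL = L$ contains a power of $\fa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $1 = \sum_{|\alpha|=n} \alpha\alpha^*$ and $r(\alpha) = \alpha^*\alpha$. For (2), note that $\alpha\beta^*\fa^n \subseteq \fa$ when $n > |\beta|$. For (3), write $1 = \sum_i x_i y_i$ with $x_i \in I$ and $y_i \in L$, and apply (2) to the span of the $y_i$.
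\end{proof}

\subsection{Morita contexts}

We regard a Morita context $(P,Q)$ between unital rings $S$ and $T$ as a ring $\left( \begin{smallmatrix} S & P \\ Q & T \end{smallmatrix} \right)$, its \emph{linking ring}, and we write both pairings as products. The context is \emph{surjective} if $PQ = S$ and $QP = T$. In that case $P$ and $Q$ are finitely generated projective on both sides. The context is \emph{$K$-linear} if the linking ring is a $K$-algebra in a way that extends the given structures on $S$ and $T$.

\begin{lemma} \label{center-lem}
Suppose that some closed path in $E$ has an exit, and that any two vertices of $E$ have paths to a common vertex. Then the center of $L_R(E)$ is $R$.
\end{lemma}

\begin{proof}
Some vertex on a closed path emits at least two edges. Let $\mu$ be a shortest closed path based at this vertex, and let $f$ be an edge with $s(f) = s(\mu)$ that does not occur in $\mu$. Let $z = \sum_i r_i \alpha_i \beta_i^*$ be central, and put $\gamma := \mu^n f$ with $n$ larger than every $|\alpha_i|$ and $|\beta_i|$. If $\gamma^* \alpha_i \beta_i^* \gamma \neq 0$, then $\gamma = \alpha_i \alpha' = \beta_i \beta'$, and one of $\alpha'$, $\beta'$ extends the other. Both end with their only occurrence of $f$, so they are equal. Hence $z \, r(f) = \gamma^* z \gamma = c \, r(f)$ for some $c \in R$.

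The central element $z' := z - c1$ annihilates $r(f)$, and so it annihilates every vertex that can be reached from $r(f)$. If $z' \neq 0$, then by \cite[Lemma~6.4]{Tom} there is a path $\nu$ such that $z'\nu$ is a nonzero linear combination of paths ending at $r(\nu)$. Choose a path $\delta$ from $r(\nu)$ to a vertex that can be reached from $r(f)$. Then $0 \neq z'\nu\delta = \nu\delta z' r(\delta) = 0$, which is absurd. Thus $z = c1$.
\end{proof}

\begin{proposition} \label{field-prop}
Suppose that $E$ and $F$ satisfy the hypotheses of Lemma~\ref{center-lem}, as irreducible graphs do. If $L_R(E)$ and $L_R(F)$ are Morita equivalent as rings and $K$ is the quotient of $R$ by a maximal ideal, then there is a surjective $K$-linear Morita context between $L_K(E)$ and $L_K(F)$.
\end{proposition}

\begin{proof}
The center of the linking ring of a surjective context maps isomorphically onto the center of each corner. By Lemma~\ref{center-lem} this gives an automorphism $\sigma$ of $R$. Recall from \cite[Theorem~8.1]{Tom} that $L_R(F) = R \otimes_\Z L_\Z(F)$. If we compose the identification of $L_R(F)$ with the second corner with $\sigma \otimes \operatorname{id}$, the context becomes $R$-linear. Now apply $K \otimes_R -$ to the linking ring.
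\end{proof}

\section{The Boundedness Theorem} \label{bounded-sec}

In this section $E$ and $F$ have no sinks. For subspaces $X$ and $Y$ of a vector space, write $X \lesssim Y$ if $X \cap Y$ has finite codimension in $X$; equivalently, if $X \subseteq Y + W$ with $W$ finite-dimensional. This relation is transitive and is preserved by linear maps and finite sums. If $X \lesssim Y$ and $X \lesssim Y'$, then $X \lesssim Y \cap Y'$.

\begin{definition}
A subspace $X$ of a left $L_K(E)$-module $Z$ is \emph{almost invariant} if $aX \lesssim X$ for every $a \in L_K(E)$. It is \emph{bounded} if $X \subseteq AW$ for some finite-dimensional subspace $W \subseteq Z$.
\end{definition}

It is enough to check almost invariance on edges and ghost edges, since they generate $L_K(E)$. The intersection of two almost invariant subspaces is almost invariant. By Lemma~\ref{path-lem}(2) the subspace $A$ of $L_K(E)$ is almost invariant, and hence so is $AW$ for every finite-dimensional $W \subseteq Z$. If $X \lesssim Y$ and $Y$ is bounded, then $X$ is bounded.

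\begin{lemma} \label{pullback-lem}
Let $\pi : Z \to Z'$ be a homomorphism of left $L_K(E)$-modules, and let $X \subseteq Z$ be almost invariant. If $\pi(X)$ is bounded and $X \cap \ker \pi$ is finite-dimensional, then $X$ is bounded.
\end{lemma}

\begin{proof}
Choose finite-dimensional $W \subseteq Z$ and $W' \subseteq Z'$ such that $e^*X \subseteq X + W$ for every edge $e$ and $\pi(X) \subseteq AW'$. Put $V_n := \sum_{|\alpha| \leq n} \alpha W'$ and $X_n := X \cap \pi^{-1}(V_n)$. Each $X_n$ is finite-dimensional, and $X = \bigcup_n X_n$. Let $U := \pi(W) + \sum_e e^*W'$, and choose $m$ with $U \cap AW' \subseteq V_m$.

Suppose that $n > m$ and $x \in X_n$. Write $e^*x = x_e + w_e$ with $x_e \in X$ and $w_e \in W$. Since $e^*V_n \subseteq V_{n-1} + e^*W'$, we have
$$\pi(x_e) \in (V_{n-1} + U) \cap AW' = V_{n-1} + (U \cap AW') = V_{n-1}.$$
Thus $x = \sum_e ee^*x \in AX_{n-1} + AW$. By induction, $X \subseteq A(X_m + W)$.
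\end{proof}

\begin{lemma} \label{growth-lem}
Let $w \in E^0$ be the base of two closed paths with different first edges. If $X \subseteq Z$ is almost invariant and $wX$ is infinite-dimensional, then there is a bounded almost invariant subspace $Y \subseteq X$ such that $wY$ is infinite-dimensional.
\end{lemma}

\begin{proof}
Call the closed paths $\mu_1$ and $\mu_2$, so that $\mu_i^*\mu_j = \delta_{i,j} w$. The space $X_w := X \cap wZ$ has finite codimension in $wX$, and $\mu_i X_w \lesssim X_w$. So there are a finite-dimensional $W \subseteq Z$ and linear maps $t_i : X_w \to X_w$ with $\mu_i x - t_i x \in W$ for all $x \in X_w$. The map $(x_1,x_2) \mapsto \mu_1x_1 + \mu_2x_2$ is injective on $X_w \oplus X_w$. Hence the kernel of $(x_1,x_2) \mapsto t_1x_1 + t_2x_2$ has dimension at most $\dim W$.

Choose $U \subseteq X_w$ with $\dim W < \dim U < \infty$, and put $Y := X \cap A(U+W)$. This subspace is bounded and almost invariant. The space $U' := Y \cap wZ$ contains $U$ and is stable under $t_1$ and $t_2$. If it were finite-dimensional, we would have $2\dim U' - \dim W \leq \dim U'$, contrary to $\dim U' > \dim W$. Since $U' \subseteq wY$, the lemma follows.
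\end{proof}

\begin{lemma} \label{graph-lem}
Let $Y \subseteq B$ be an almost invariant subspace of $L_K(F)$, and let $v \in F^0$ be such that $vY$ is infinite-dimensional. Then there is an injective linear map $\theta : Bv \to Y$ whose graph is an almost invariant subspace of $L_K(F) \oplus L_K(F)$.
\end{lemma}

\begin{proof}
Choose a finite-dimensional $W \subseteq B$ and linear maps $t_f : Y \to Y$, for $f \in F^1$, with $fy - t_f y \in W$ for all $y \in Y$. The space $Y \cap vB$ has finite codimension in $vY$, so it contains a nonzero $y$ whose degree exceeds the degree of every element of $W$. Define $\theta$ on the paths ending at $v$ by $\theta(v) := y$ and $\theta(f\beta) := t_f \theta(\beta)$. By induction, $\theta(\beta) - \beta y$ has degree less than $|\beta| + \deg y$. So for nonzero $b \in Bv$, the top homogeneous component of $\theta(b)$ is the product of the top components of $b$ and $y$, and this product is nonzero. Thus $\theta$ is injective.

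The graph of $\theta$ is spanned by the vectors $\xi_\beta := (\beta, \theta(\beta))$. Put $W' := 0 \oplus \sum_{u \in F^0} uW$. We have $\xi_{f\beta} - f\xi_\beta \in W'$ whenever $f\beta$ is a path, and consequently $\xi_\beta - s(\beta)\xi_\beta \in W'$ for every $\beta$. Let $g$ be an edge. Then $g\xi_\beta$ lies in $\xi_{g\beta} + W'$ if $r(g) = s(\beta)$, and in $gW'$ otherwise. Also $g^*\xi_{f\beta} \in \delta_{f,g}\xi_\beta + W' + g^*W'$. These formulas cover everything except the single vector $g^*\xi_v$, so the graph is almost invariant.
\end{proof}

\begin{theorem}[Boundedness Theorem] \label{bounded-thm}
Let $E$ and $F$ be graphs with no sinks, and suppose that $E$ satisfies Condition~(L). If $(P,Q)$ is a surjective $K$-linear Morita context between $L_K(E)$ and $L_K(F)$, then every finitely generated right $B$-submodule of $P$ is contained in a finitely generated left $A$-submodule of $P$.
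\end{theorem}

\begin{proof}
Let $X = \sum_i p_iB$ be the given submodule. After enlarging it, we may assume that the $p_i$ generate $P$ as a right $L_K(F)$-module. For $a \in L_K(E)$ we may then write $ap_i = \sum_j p_j y_{ji}$ with $y_{ji} \in L_K(F)$. It follows that if $G$ is an almost invariant subspace of $L_K(F)^n$, then $\sum_i p_iG$ is an almost invariant subspace of $P^n$. In particular, $X$ is almost invariant. We fix $v \in F^0$ and show that $Xv$ is bounded, which suffices.

The ideal $PvQ$ of $L_K(E)$ is nonzero, so by the Cuntz-Krieger Uniqueness Theorem \cite[Theorem~6.5]{Tom} it contains a vertex. The vertices in an ideal form a hereditary set, so $PvQ$ contains a strongly connected component of $E$ that no edge leaves. Because $E$ has no sinks and satisfies Condition~(L), some vertex $w$ of this component emits two edges. Thus $w \in PvQ$ is the base of two closed paths with different first edges.

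Since $wXL_K(F) = wP \neq 0$, there are $x \in wX$ and $q \in Q$ with $qx \neq 0$. By Lemma~\ref{path-lem}, $qxB$ contains a nonzero right ideal of $B$, and such a right ideal is infinite-dimensional because $F$ has no sinks. So $wX$ is infinite-dimensional. Lemma~\ref{growth-lem} gives a bounded almost invariant $Y \subseteq X$ with $wY$ infinite-dimensional.

Choose finitely many $q_j \in Q$ that generate $Q$ as a right $L_K(E)$-module and satisfy $1 \in \sum_j Pq_j$ and $w \in \sum_j Pvq_j$. As in the first paragraph, $Y' := \sum_j q_jY$ is an almost invariant subspace of $L_K(F)$. The space $vY'$ is infinite-dimensional because $wY$ is. Also $Y' \subseteq \sum_{i,j} q_jp_iB \lesssim B$. We may therefore apply Lemma~\ref{graph-lem} to $Y' \cap B$ and obtain an injective linear map $\theta : Bv \to Y'$ whose graph $G$ is almost invariant.

Consider the almost invariant subspace $G' := \sum_i p_iG$ of $P \oplus P$. Its image under the second projection lies in $\sum_{i,j} p_iq_jY \lesssim Y$, and so is bounded. Let $D := \{ x \in P : (x,0) \in G' \}$. For each $j$ we have $q_jD \oplus 0 \subseteq \sum_i q_jp_iG \lesssim G$, while $G \cap (L_K(F) \oplus 0) = 0$ because $\theta$ is injective. Hence each $q_jD$ is finite-dimensional, and therefore so is $D$. By Lemma~\ref{pullback-lem}, $G'$ is bounded. Its image under the first projection is $Xv$, so $Xv$ is bounded.
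\end{proof}

\begin{remark}
Condition~(L) cannot be omitted, as the automorphism $x \mapsto x^{-1}$ of $K[x,x^{-1}]$ shows. The practice of comparing subspaces up to finite dimension is taken from Tate \cite{Tate}. The almost invariance of $A$ is an algebraic form of the familiar Toeplitz extension of a Cuntz-Krieger algebra.
\end{remark}

\section{The Lifting Theorem} \label{lifting-sec}

\begin{definition}
A $K$-linear Morita context $(M,N)$ between the path algebras $A$ and $B$ is \emph{admissible} if, for some $n$,
$$\fa^n \subseteq MN \subseteq \fa \qquad \text{and} \qquad \fb^n \subseteq NM \subseteq \fb.$$
It is \emph{projective} if $M$ and $N$ are finitely generated projective on both sides. We write $\Gamma$ for its linking ring, and $1_A, 1_B \in \Gamma$ for the units of the corners.
\end{definition}

\begin{lemma} \label{injective-lem}
Let $E$ and $F$ have no sinks, and let $(M,N)$ be an admissible projective context. If $U$ is a right $\Gamma$-module and $U1_B$ is projective over $B$, then the multiplication map $U1_B \otimes_B N \to U1_A$ is injective. The same holds with $A$ and $B$ interchanged. In particular, $M \otimes_B N \cong MN$ and $N \otimes_A M \cong NM$.
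\end{lemma}

\begin{proof}
If $\sum_i u_in_i = 0$, then $(\sum_i u_i \otimes n_i)mn = \sum_i u_in_im \otimes n = 0$ for all $m \in M$ and $n \in N$. So the kernel is annihilated by a power of $\fa$. Since $U1_B \otimes_B N$ is a projective right $A$-module, the kernel is zero by Lemma~\ref{path-lem}(1).
\end{proof}

\begin{proposition} \label{descent-prop}
If $E$ and $F$ have no sinks and there is an admissible context between $A$ and $B$, then $L_K(E)$ and $L_K(F)$ are Morita equivalent.
\end{proposition}

\begin{proof}
For an ideal $I$ of $A$, call a right $A$-module $X$ \emph{$I$-closed} if the natural map $X \to \Hom_A(I,X)$ is bijective; that is, if $\Hom_A(A/I,X) = \Ext^1_A(A/I,X) = 0$. By the theorem of Kato and M\"uller \cite{Mul}, any Morita context $(M,N)$ induces an equivalence between the $MN$-closed $A$-modules and the $NM$-closed $B$-modules.

Let $I := MN$. If $X$ is $\fa$-closed, then it is $I$-closed, because the composition factors of $A/I$ are summands of $A/\fa$. If $X$ is $I$-closed, then $\Hom_A(A/\fa,X) = 0$. Hence $\Hom_A(\fa/I,X) = 0$, so $\Ext^1_A(A/\fa,X)$ embeds in $\Ext^1_A(A/I,X) = 0$, and $X$ is $\fa$-closed.

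Finally, $X$ is $\fa$-closed exactly when $x \mapsto (xe)_e$ is a bijection from $X$ onto $\bigoplus_{e \in E^1} Xr(e)$. This happens exactly when the action of $A$ extends to $L_K(E)$, the inverse map being $(x_e)_e \mapsto \sum_e x_ee^*$. The extension is unique and is respected by $A$-linear maps. So the $MN$-closed modules form the category of right $L_K(E)$-modules, and similarly for $F$.
\end{proof}

\begin{theorem}[Lifting Theorem] \label{lifting-thm}
Let $E$ and $F$ be graphs that satisfy Condition~(L) and have no sinks or sources. If $(P,Q)$ is a surjective $K$-linear Morita context between $L_K(E)$ and $L_K(F)$, then there are $M \subseteq P$ and $N \subseteq Q$ that form an admissible projective context between $A$ and $B$ and satisfy $ML_K(F) = P$ and $NL_K(E) = Q$.
\end{theorem}

\begin{proof}
Choose finite-dimensional $U \subseteq P$ and $U' \subseteq Q$ with $UL_K(F) = P$ and $U'L_K(E) = Q$. Applying Theorem~\ref{bounded-thm} in both directions gives finite-dimensional $W \subseteq P$ and $W' \subseteq Q$ with $UB \subseteq AW$ and $U'A \subseteq BW'$. By Lemma~\ref{path-lem}(2) there is an $n$ such that $WU'\fa^n \subseteq \fa$ and $W'U\fb^n \subseteq \fb$. Define
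$$M := AU\fb^n \qquad \text{and} \qquad N := BU'\fa^n.$$
Then $MN \subseteq A(UB)U'\fa^n \subseteq AWU'\fa^n \subseteq \fa$. Lemma~\ref{path-lem}(1) gives $ML_K(F) = P$ and $NL_K(E) = Q$. Hence $MNL_K(E) = MQ = PQ = L_K(E)$, and $MN$ contains a power of $\fa$ by Lemma~\ref{path-lem}(3). The same reasoning applies to $NM$, so the context is admissible.

Since $E$ has no sources, $PN \supseteq L_K(E)MN = L_K(E)$. Write $1 = \sum_i p_in_i$ with $p_i \in P$ and $n_i \in N$. The map $m \mapsto (n_im)_i$ embeds $M$ in a free right $B$-module. So $M = \bigoplus_j m_jB$, with each summand nonzero and projective. If $\sum_j m_jy_j = 0$ with $y_j \in L_K(F)$, then multiplying on the right by long paths shows that each $m_jy_j$ is annihilated by a power of $\fb$, and hence is zero. Thus $P = \bigoplus_j m_jL_K(F)$. As $P$ is finitely generated, there are only finitely many summands.

Similarly, $NP = NML_K(F) = L_K(F)$, so we may write $1 = \sum_i n_i'p_i'$. Then $m \mapsto (mn_i')_i$ embeds $M$ in a free left $A$-module, and $M$ is a direct sum of modules $Av$. The number of summands is $\dim M/\fa M$. This is finite, because $M/\fa M$ is a finitely generated right $B$-module annihilated by $NM$. By symmetry, $N$ is also finitely generated projective on both sides.
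\end{proof}

\begin{remark}
That $L_K(E)$ is a localization of the path algebra is well known; see \cite{AB}. Proposition~\ref{descent-prop} simply combines this with \cite{Mul}, and the new point is its converse. The closest earlier result is that of Bilich and Dor-On \cite{BD}, who show that a \emph{graded} Morita equivalence forces strong shift equivalence of the adjacency matrices. Their proof takes place in the degree-zero subalgebra, which an ungraded equivalence need not preserve.
\end{remark}

\section{Comparison with graph $C^*$-algebras} \label{Cstar-sec}

In this section $E$ and $F$ are the graphs with vertices $u,v,w$ and $u',v',w'$, respectively, and adjacency matrices
$$\sA_E = \begin{pmatrix} 1&1&0 \\ 0&2&1 \\ 0&0&1 \end{pmatrix} \qquad \text{and} \qquad \sA_F = \begin{pmatrix} 1&1&2 \\ 0&2&1 \\ 0&0&1 \end{pmatrix}.$$
This is the pair in \cite[Figure~1(b)]{ERRS1}, and it is proven in \cite{ERRS1} that $C^*(E)$ and $C^*(F)$ are stably isomorphic.

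\begin{theorem} \label{counter-thm}
For every nonzero commutative ring $R$ with unit, the rings $L_R(E)$ and $L_R(F)$ are not Morita equivalent.
\end{theorem}

\begin{proof}
Suppose that they are. By Proposition~\ref{field-prop} there are a field $K$ and a surjective $K$-linear context $(P,Q)$ between $L := L_K(E)$ and $L' := L_K(F)$. Let $\Lambda$ be its linking ring, and let $c$ and $c'$ be the loops at $u$ and $u'$.

The ideals of $L$ that are generated by vertices form a chain $0 \subset I_1 \subset I_2 \subset L$, where $I_1$ is generated by $w$ and $I_2$ by $v$ and $w$. The same is true in $L'$. For a vertex $x$, the ideal $QxP$ is the trace ideal of the finitely generated projective $L'$-module $xP$, so it is generated by vertices. By symmetry, the correspondence $I \mapsto QIP$ matches the two chains. Let $J_1 \subset J_2$ be the corresponding ideals of $\Lambda$. The module $wP$ is a direct sum of copies of $w'L'$, and its endomorphism ring $wLw$ is a Laurent polynomial ring. Hence $wP \cong w'L'$, and $[w] = [w']$ in $K_0(J_2)$.

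The ring $\Lambda/J_2$ is the linking ring of a surjective context between $K[c,c^{-1}]$ and $K[c',c'^{-1}]$. Its bimodules are free of rank one, so there are $p \in P$ and $q \in Q$ with $pq \equiv u$ and $qp \equiv u'$ modulo $J_2$. The map $y \mapsto pyq$ induces a $K$-algebra isomorphism of the two Laurent polynomial rings. Thus $pc'q \equiv \lambda c^{\varepsilon}$ for some $\lambda \in K \setminus \{0\}$ and $\varepsilon = \pm 1$.

The corners of $\Lambda/J_1$ are the Leavitt path algebras of the graphs obtained by deleting $w$ and $w'$. These graphs have no sinks and satisfy Condition~(L). Apply Theorem~\ref{bounded-thm} to them, and then pass to $\Lambda/J_2$. We find that $K[c^\varepsilon] = pK[c']q$ lies in a finitely generated $K[c]$-submodule of $K[c,c^{-1}]$. Therefore $\varepsilon = 1$.

It follows that $\lambda c + (1-u)$ and $c' + (1-u')$ have conjugate invertible images in $\Lambda/J_2$. In $\Lambda$ they have left inverses $\lambda^{-1}c^* + (1-u)$ and $c'^* + (1-u')$. Applying the connecting map $K_1(\Lambda/J_2) \to K_0(J_2)$ gives $[u - cc^*] = [u' - c'c'^*]$; that is,
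$$[v] = [v'] + 2[w'] \quad \text{in } K_0(J_2).$$
The relations at $v$ and $v'$ give $[v] = -[w]$ and $[v'] = -[w']$. Since $[w] = [w']$, we conclude that $2[w] = 0$ in $K_0(J_2)$.

Because $L$ is a full corner of $\Lambda$, the corner embedding $L \to M_n(L)$ extends for some $n$ to a nonunital homomorphism $\Lambda \to M_n(L)$. This takes $J_2$ into $M_n(I_2)$, so $2[w] = 0$ in $K_0(I_2)$. However, $I_2$ has local units and has as a full corner the Leavitt path algebra of the subgraph on $\{v,w\}$ \cite[Theorem~7.9 and Lemma~7.15]{Tom}. So $K_0(I_2)$ is generated by $[v]$ and $[w]$ subject only to $[v] = 2[v] + [w]$, and $[w]$ has infinite order. This is a contradiction.
\end{proof}

\begin{corollary} \label{counter-cor}
There is a finite graph $F'$ such that $C^*(E) \cong C^*(F')$, while $L_R(E)$ and $L_R(F')$ are not Morita equivalent for any nonzero commutative ring $R$ with unit.
\end{corollary}

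\begin{proof}
The algebra $C^*(E)$ is isomorphic to the corner of $C^*(F) \otimes \mathcal{K}$ determined by a full projection. By \cite[Theorem~7.1]{AMP} this projection is equivalent to a direct sum of vertex projections, say with multiplicities $n_x$. Fullness gives $n_{u'} \geq 1$, and by using the relation at $u'$ we may arrange that every $n_x \geq 1$. Form $F'$ by adding, for each $x \in F^0$, exactly $n_x - 1$ sources that each emit one edge to $x$. Then $C^*(F')$ is isomorphic to this corner, and $L_R(F)$ is a full corner of $L_R(F')$. Now apply Theorem~\ref{counter-thm}.
\end{proof}

\begin{remark}
Abrams and Tomforde \cite{AT} conjectured that isomorphism, or Morita equivalence, of complex Leavitt path algebras implies the same relation for the graph $C^*$-algebras. The results above concern the opposite implications. The graphs $E$ and $F$ were introduced in \cite{ERRS1} to show that stable isomorphism of graph $C^*$-algebras is not generated by the flow equivalence moves and the Cuntz splice, and the classification in \cite{ERRS3} uses a further move for this reason. Theorem~\ref{counter-thm} shows that this classification does not carry over to Leavitt path algebras, whatever the effect of the Cuntz splice may be.
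\end{remark}

\section{The Cartan determinant} \label{Cartan-sec}

A finite-dimensional $K$-algebra $C$ is \emph{split} if every simple module has endomorphism ring $K$. Its \emph{Cartan determinant} $\operatorname{cd}(C)$ is the determinant of the matrix of multiplicities of the simple modules in their projective covers. If $C$ has finite global dimension, then $\operatorname{cd}(C) = \pm 1$ \cite{Eil}, and the \emph{Cartan determinant conjecture} asserts that $\operatorname{cd}(C) = 1$.

For $C$ split and of finite global dimension, $\operatorname{cd}(C)$ is the determinant of the Euler form
$$\chi(V,V') := \sum_i (-1)^i \dim \Ext^i(V,V')$$
on the Grothendieck group of finite-dimensional modules. Indeed, the determinant of an integral bilinear form does not depend on the basis, and we may use the basis of indecomposable projectives.

Until Theorem~\ref{Cartan-thm}, we fix graphs $E$ and $F$ with no sinks and an admissible projective context $(M,N)$ with linking ring $\Gamma$. We will enlarge $\Gamma$ to an algebra $\Sigma$ and compute the determinant of its Euler form in two ways. Since $\fb$ acts nilpotently on both sides of $B/NM$, there is a chain of two-sided ideals
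$$B = Y_0 \supset Y_1 \supset \cdots \supset Y_k = NM$$
with one-dimensional quotients.

\begin{definition}
A \emph{filtered module} is a right $\Gamma$-module $U$ with submodules $U = U^0 \supseteq U^1 \supseteq \cdots \supseteq U^k$. We write $\Hom(U,T)$ for the $\Gamma$-linear maps that take each $U^j$ into $T^j$. For $0 \leq l \leq k$, let $Z_l$ be the submodule $N \oplus Y_l$ of $1_B\Gamma = N \oplus B$, filtered by
$$Z_l^j := N \oplus Y_{\max(l,j)}.$$
Let $Z_\infty$ be $1_A\Gamma = A \oplus M$ with the constant filtration. Put
$$Z := Z_0 \oplus \cdots \oplus Z_{k-1} \oplus Z_\infty \qquad \text{and} \qquad \Sigma := \Hom(Z,Z).$$
\end{definition}

Let $\add Z$ denote the direct summands of finite direct sums of copies of $Z$. By Lemma~\ref{injective-lem} we have $Z_k \cong N \otimes_A Z_\infty$, so $Z_k \in \add Z_\infty$. For every $U \in \add Z$, the modules $U1_A$ and $U1_B$ are finitely generated projective over $A$ and $B$, each $U^j$ is finitely generated over $\Gamma$, and $U/U^k$ is finite-dimensional. Evaluation at $1_A$ and $1_B$ gives
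\begin{equation} \label{eval-eq}
\Hom(Z_\infty,U) = U1_A \qquad \text{and} \qquad \Hom(Z_0,U) = U1_B,
\end{equation}
where the second equality uses $Y_lY_j \subseteq Y_{\max(l,j)}$. We may therefore identify $\Gamma$ with the corner of $\Sigma$ belonging to $Z_\infty \oplus Z_0$.

For $U \in \add Z$, the right $\Sigma$-module $H(U) := \Hom(Z,U)$ is finitely generated projective. For a right $\Sigma$-module $V$ we put $V(U) := \Hom_\Sigma(H(U),V)$, so that $V(Z_\infty) = V1_A$ and $H(T)(U) = \Hom(U,T)$.

\begin{lemma} \label{sequences-lem}
Let $C := \Sigma/\Sigma 1_B \Sigma$. For $0 \leq l < k$, $a \in E^0$, and $v \in F^0$, there are exact sequences of right $\Sigma$-modules
\begin{gather}
0 \to H(Z_{l+1}) \to H(Z_l) \to \Delta_l \to 0, \label{seq-l} \\
0 \to \textstyle\bigoplus_{s(e)=a} r(e)\Sigma \to a\Sigma \to \Delta_a \to 0, \label{seq-a} \\
0 \to \textstyle\bigoplus_{s(f)=v} r(f)\Sigma \to v\Sigma \to \nabla_v \to 0, \label{seq-v} \\
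0 \to H(Z1_B \otimes_B Z_0) \to \Sigma \to C \to 0, \label{seq-C}
\end{gather}
in which $\Delta_a = a\Sigma/a\fa\Sigma$, $\nabla_v = v\Sigma/v\fb\Sigma$, and all four right-hand terms are finite-dimensional.
\end{lemma}

\begin{proof}
Let $\iota : T' \to T$ be an injective morphism in $\add Z$ with finite-dimensional cokernel. Then $H(\iota)$ is injective, and $\phi \in H(T)$ lies in its image exactly when $\phi(Z^j) \subseteq \iota(T'^j)$ for all $j$. So the cokernel of $H(\iota)$ embeds in $\prod_j \Hom_\Gamma(Z^j, T/\iota(T'^j))$, which is finite-dimensional.

We apply this four times. The inclusion $Z_{l+1} \to Z_l$ gives \eqref{seq-l}. Since $Z_\infty$ is a finitely generated projective left $A$-module, we may use $a\fa \otimes_A Z_\infty \to aZ_\infty$, which gives \eqref{seq-a}. In the same way $v\fb \otimes_B Z_0 \to vZ_0$ gives \eqref{seq-v}. Finally, the evaluation map $Z1_B \otimes_B Z_0 \to Z$ is injective by Lemma~\ref{injective-lem}, and its cokernel is a finitely generated $A$-module annihilated by $MN$. By \eqref{eval-eq}, applying $H$ to it gives the multiplication map $\Sigma 1_B \otimes_B 1_B\Sigma \to \Sigma$, and hence \eqref{seq-C}.
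\end{proof}

Call a finite-dimensional right $\Sigma$-module $V$ \emph{nilpotent} if $V\fa^n = 0$ for some $n$. Since $(NM)^{n+1} = N(MN)^nM$, and symmetrically, this is equivalent to $V\fb^n = 0$ for some $n$. The nilpotent modules are closed under subquotients and extensions. We write $\mathcal{G}$ for their Grothendieck group, which is free on the simple ones. The modules $\Delta_a 1_A = aA/a\fa$ and $\nabla_v 1_B = vB/v\fb$ are one-dimensional, so $\Delta_a$ and $\nabla_v$ are nilpotent. So are all finite-dimensional $C$-modules.

\begin{lemma} \label{first-basis-lem}
Every nilpotent $\Sigma$-module has a finite resolution by finitely generated projective modules, and every simple nilpotent module has endomorphism ring $K$. The Euler form on $\mathcal{G}$ has determinant $d(E)$.
\end{lemma}

\begin{proof}
If $l < i \leq k$, a morphism $Z_i \to Z_l$ takes $Z_i = Z_i^i$ into $Z_l^i \subseteq Z_{l+1}$. An endomorphism of $Z_l$ acts by a scalar on the line $Z_l/Z_{l+1}$. Also $Z_l1_A = Z_{l+1}1_A$. Since $Z_{l+1}$ carries the filtration induced from $Z_l$, these facts give
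\begin{equation} \label{triangular-eq}
\dim \Delta_l(Z_l) = 1, \qquad \Delta_l(Z_i) = 0 \ \text{ for } i > l, \qquad \Delta_l 1_A = 0.
\end{equation}
In particular, $\Delta_l$ is nilpotent.

Say that a nilpotent module is \emph{good} if it has a finite resolution by finitely generated projectives and its class is an integer combination of the $[\Delta_l]$ and $[\Delta_a]$. If two terms of a short exact sequence of nilpotent modules are good, so is the third. Hence $V$ is good if it receives a map from a good module with good kernel and cokernel.

Suppose first that $V \neq 0$ and $V1_A = 0$, and let $l<k$ be maximal with $V(Z_l) \neq 0$. Then $V(Z_{l+1}) = 0$; for $l = k-1$ this uses $Z_k \in \add Z_\infty$. By \eqref{seq-l} and \eqref{triangular-eq}, a basis of $V(Z_l)$ determines a map $\Delta_l^m \to V$ whose kernel and cokernel vanish on $Z_\infty$ and on every $Z_i$ with $i \geq l$. By induction on $l$, the module $V$ is good. Now suppose that $V1_A \neq 0$. There are a vertex $a$ and a nonzero $x \in Va$ with $x\fa = 0$, and $x$ determines a map $\Delta_a \to V$. Its kernel is annihilated by $1_A$, and its cokernel $V'$ has $\dim V'1_A < \dim V1_A$. By induction, every nilpotent module is good.

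Define $\delta : \mathcal{G} \to \Z^k \oplus \Z^{E^0}$ by $\delta[V] := \big( (\dim V(Z_l))_{l<k}, (\dim Va)_a \big)$. By \eqref{triangular-eq}, its values on the $[\Delta_l]$ and $[\Delta_a]$ form a unitriangular matrix. So these classes are a basis of $\mathcal{G}$, and $\delta$ is an isomorphism. If $V$ is simple, then $\delta[V]$ is a primitive vector whose entries are all divisible by $\dim \End_\Sigma(V)$. Thus $\End_\Sigma(V) = K$.

By \eqref{seq-l} and \eqref{seq-a},
\begin{align*}
\chi(\Delta_l,V) &= \dim V(Z_l) - \dim V(Z_{l+1}), \\
\chi(\Delta_a,V) &= \dim Va - \textstyle\sum_b \sA_E(a,b) \dim Vb.
\end{align*}
Hence the matrix $(\chi(\Delta_i,\Delta_l))_{i,l<k}$ is unitriangular, $\chi(\Delta_a,\Delta_l) = 0$, and $(\chi(\Delta_a,\Delta_b))_{a,b} = \sI - \sA_E$. The determinant is therefore $d(E)$.
\end{proof}

\begin{lemma} \label{second-basis-lem}
The algebra $C$ is split and has finite global dimension, and the Euler form on $\mathcal{G}$ has determinant $d(F) \operatorname{cd}(C)$.
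\end{lemma}

\begin{proof}
The first term of \eqref{seq-C} is a summand of a direct sum of copies of $1_B\Sigma$, so it has no nonzero maps to a $C$-module $V'$. Thus $\Ext^i_\Sigma(C,V') = 0$ for $i \geq 1$. It follows that projective resolutions over $C$ compute $\Ext_\Sigma(-,V')$, so $\Ext^i_C(V,V') = \Ext^i_\Sigma(V,V')$ for all $C$-modules $V$ and $V'$. By Lemma~\ref{first-basis-lem}, $C$ is split and each simple $C$-module has finite projective dimension. So $C$ has finite global dimension.

If $V$ is nilpotent and $V1_B \neq 0$, a nonzero $x \in Vv$ with $x\fb = 0$ gives a map $\nabla_v \to V$. Its kernel is a $C$-module, and its cokernel $V'$ has $\dim V'1_B < \dim V1_B$. By induction, the $\nabla_v$ and the simple $C$-modules generate $\mathcal{G}$. They form a basis, because $\dim \nabla_v v' = \delta_{v,v'}$ for $v,v' \in F^0$, while $C$-modules are annihilated by $F^0$. By \eqref{seq-v} we have $(\chi(\nabla_v,\nabla_{v'}))_{v,v'} = \sI - \sA_F$, and $\chi(\nabla_v,V) = 0$ for every finite-dimensional $C$-module $V$. In this basis the Euler form is thus block triangular, with determinant $d(F)\operatorname{cd}(C)$.
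\end{proof}

\begin{theorem} \label{Cartan-thm}
Let $E$ and $F$ be graphs that satisfy Condition~(L) and have no sinks or sources. If $L_K(E)$ and $L_K(F)$ are Morita equivalent as $K$-algebras, then there is a split finite-dimensional $K$-algebra $C$ of finite global dimension with
$$d(E) = d(F) \operatorname{cd}(C).$$
\end{theorem}

\begin{proof}
Theorem~\ref{lifting-thm} provides an admissible projective context. Compare Lemma~\ref{first-basis-lem} with Lemma~\ref{second-basis-lem}.
\end{proof}

\begin{corollary} \label{Cartan-cor}
Let $E$ and $F$ be irreducible graphs with $d(E) \neq d(F)$. If $L_R(E)$ and $L_R(F)$ are Morita equivalent as rings, then over the quotient of $R$ by any maximal ideal there is a split finite-dimensional algebra of finite global dimension with Cartan determinant $-1$.
\end{corollary}

\begin{proof}
Combine Proposition~\ref{field-prop} and Theorem~\ref{Cartan-thm}.
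\end{proof}

\begin{corollary} \label{classify-cor}
Suppose that the Cartan determinant conjecture holds for split $K$-algebras, and let $L_K(E)$ and $L_K(F)$ be purely infinite simple. Then they are Morita equivalent if and only if $d(E) = d(F)$ and their $K_0$-groups are isomorphic. They are isomorphic if and only if, in addition, the isomorphism of $K_0$-groups can be chosen to preserve the class of the unit.
\end{corollary}

\begin{proof}
Sufficiency is Theorem~\ref{ALPS-thm}. For necessity, delete sources and apply Corollary~\ref{Cartan-cor} with $R = K$.
\end{proof}

\begin{remark}
The Cartan determinant conjecture is known for algebras of global dimension two \cite{Zac}, for positively graded algebras with semisimple degree-zero part \cite{Wil}, and for representation-finite algebras over an algebraically closed field \cite{Eno}. It is open in general; see \cite{LSZ}. The passage from $\Gamma$ to $\Sigma$ is modeled on Auslander's method, refined by Dlab and Ringel \cite{DR}, of realizing an algebra as a corner of an algebra of finite global dimension. The factorization of a Cartan determinant along an idempotent ideal, used in Lemma~\ref{second-basis-lem}, is a standard device in that subject.
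\end{remark}

\section{Enlarging graphs and the Cuntz splice} \label{dichotomy-sec}

We now show that an admissible context can be extended when new vertices are attached to one of the graphs. In this way a single Morita equivalence that changes the sign of $d$ produces all the others.

Let $E$ and $F$ have no sinks, suppose that $d(E)$ and $d(F)$ are nonzero, and let $(M,N)$ be an admissible projective context. For $a,b \in E^0$ and $v \in F^0$, let $\mathsf{U}(a,v)$ be the multiplicity of $vB$ in $aM$, let $\mathsf{V}(v,a)$ be the multiplicity of $Bv$ in $Na$, and let $\mathsf{W}(a,b) := \dim a(A/MN)b$.

\begin{lemma} \label{resolvent-lem}
We have $(\sI - \sA_E)^{-1} = \mathsf{W} + \mathsf{U}(\sI - \sA_F)^{-1}\mathsf{V}$.
\end{lemma}

\begin{proof}
The right $B$-module $D_a := aM/a\fa M$ is annihilated by $NM$, so it is nilpotent. Let $\mathsf{D}$ be the matrix with rows $\udim D_a$. Since $a\fa M \cong \bigoplus_{s(e)=a} r(e)M$, equation \eqref{colength-eq} gives
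$$(\sI - \sA_E)\mathsf{U} = \mathsf{D}(\sI - \sA_F).$$
By Lemma~\ref{injective-lem} we have $aMN/a\fa MN \cong D_a \otimes_B N$, and the dimension vector of this module is row $a$ of $\mathsf{D}\mathsf{V}$. Computing $\udim (aA/a\fa MN)$ first through the submodule $aMN$ and then through the submodule $a\fa$, we obtain
$$\mathsf{W} + \mathsf{D}\mathsf{V} = \sI + \sA_E\mathsf{W}.$$
The lemma follows by eliminating $\mathsf{D}$ from the two displayed equations.
\end{proof}

\begin{proposition} \label{enlarge-prop}
In the situation above, let $E^+$ be a graph with no sinks that is obtained from $E$ by adding new vertices and new edges, each new edge having at least one new endpoint. Then there is a graph $F^+$ with no sinks such that $L_K(E^+)$ and $L_K(F^+)$ are Morita equivalent and
$$d(E^+)/d(E) = d(F^+)/d(F).$$
\end{proposition}

\begin{proof}
Let $G$ be the set of new vertices, let $S := K^G$, and let $g$ be the unit of $S$. Form $\Gamma^+$ from $\Gamma \times S$ by freely adjoining an element $h = s(h) \, h \, r(h)$ for each new edge $h$. In other words, $\Gamma^+$ is the tensor algebra over $\Gamma \times S$ of the bimodule $\bigoplus_h (\Gamma \times S)s(h) \otimes_K r(h)(\Gamma \times S)$. The corner $A^+$ of $\Gamma^+$ at $1_A + g$ is the path algebra of $E^+$. We claim that the corner $B^+$ at $1_B + g$ is also a path algebra.

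Let $h$, $h'$, and $h''$ range over the edges from $E^0$ to $G$, from $G$ to $E^0$, and from $G$ to $G$, respectively. Put
$$\mathcal{I} := \bigoplus_h Nh, \qquad \mathcal{O} := \bigoplus_{h'} h'M, \qquad \mathcal{R} := \bigoplus_{h''} Kh'' \oplus \bigoplus_{h',h} h'Ah.$$
Cutting words at the new vertices gives
\begin{equation} \label{cut-eq}
B^+ = B \oplus \big( (S \oplus \mathcal{I}) \otimes_S T_S(\mathcal{R}) \otimes_S (S \oplus \mathcal{O}) \big),
\end{equation}
where $T_S$ denotes the tensor algebra. By Lemma~\ref{injective-lem}, multiplication $\mathcal{O} \otimes_B \mathcal{I} \to \mathcal{R}$ is injective. Its image $\bigoplus h'MNh$ has finite codimension.

Define $F^+$ by adding the vertices in $G$ to $F$, together with the following elements of $B^+$ as edges. Decompose each $Nh$ as a direct sum of modules $By \cong Bv$ with $y = vy$, and take $y$ as an edge from $v$ to $r(h)$. Decompose each $h'M$ as a direct sum of modules $yB \cong vB$ with $y = yv$, and take $y$ as an edge from $s(h')$ to $v$. Finally, for $x,x' \in G$, take a basis of a complement of $x\mathcal{O}\mathcal{I}x'$ in $x\mathcal{R}x'$ as the edges from $x$ to $x'$.

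These choices define a homomorphism from the path algebra of $F^+$ to $B^+$. The paths of positive length that meet $G$ only at their range map to a basis of $\mathcal{I}$. Those that meet $G$ only at their source map to a basis of $\mathcal{O}$, and those that meet $G$ exactly at their two ends map to a basis of $\mathcal{R}$. By \eqref{cut-eq} the homomorphism is bijective, which proves the claim.

Let $\mathfrak{r}$ be the kernel of the homomorphism $\Gamma^+ \to K^{E^0} \times K^{F^0} \times S$ that fixes the vertices and kills $\fa$, $\fb$, $M$, $N$, and the new edges. Its intersections $\fa^+$ and $\fb^+$ with $A^+$ and $B^+$ are the ideals spanned by the paths of positive length. Put
$$M^+ := (1_A + g) \, \mathfrak{r} \, (1_B + g) \qquad \text{and} \qquad N^+ := (1_B + g) \, \mathfrak{r} \, (1_A + g).$$
The ideal $M^+N^+$ of $A^+$ is contained in $\fa^+$, and it contains both $MN$ and $\fa^+g\fa^+$. A long path in $E^+$ either has a new vertex in its interior or contains a long path of $E$, so $M^+N^+$ contains a power of $\fa^+$. The same argument applies to $N^+M^+$. Thus $(M^+,N^+)$ is admissible. Since $aMN \neq 0$ for every $a \in E^0$, each $h'M$ is nonzero, and so $F^+$ has no sinks. Proposition~\ref{descent-prop} now gives the Morita equivalence.

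By construction, the adjacency matrices have the form
$$\sA_{E^+} = \begin{pmatrix} \sA_E & \mathsf{X} \\ \mathsf{Y} & \mathsf{Z} \end{pmatrix} \qquad \text{and} \qquad \sA_{F^+} = \begin{pmatrix} \sA_F & \mathsf{V}\mathsf{X} \\ \mathsf{Y}\mathsf{U} & \mathsf{Z} + \mathsf{Y}\mathsf{W}\mathsf{X} \end{pmatrix}.$$
By Lemma~\ref{resolvent-lem}, the Schur complements of the upper left blocks of $\sI - \sA_{E^+}$ and $\sI - \sA_{F^+}$ both equal $\sI - \mathsf{Z} - \mathsf{Y}(\sI - \sA_E)^{-1}\mathsf{X}$. Taking determinants completes the proof.
\end{proof}

\begin{theorem} \label{dichotomy-thm}
For a field $K$, the following statements are equivalent.
\begin{enumerate}
\item Over $K$, the rings $L_2$ and $L_{2-}$ are isomorphic.
\item There are graphs $E$ and $F$ with $d(E) \neq d(F)$ such that $L_K(E)$ and $L_K(F)$ are purely infinite simple and Morita equivalent.
\item Any two purely infinite simple algebras $L_K(E)$ and $L_K(F)$ with isomorphic $K_0$-groups are Morita equivalent.
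\item The algebraic Kirchberg-Phillips question has a positive answer over $K$.
\end{enumerate}
If they hold, then the Cartan determinant conjecture is false over $K$.
\end{theorem}

\begin{proof}
Theorem~\ref{ALPS-thm}(2) shows that (3) implies (4). It is clear that (4) implies (1) and that (1) implies (2). The last assertion follows from Corollary~\ref{Cartan-cor}.

Assume (2). After deleting sources, we may suppose that $E$ and $F$ are irreducible. Since $K_0$ determines $|d|$, we have $d(F) = -d(E) \neq 0$. Proposition~\ref{field-prop} and Theorem~\ref{lifting-thm} provide an admissible projective context between their path algebras.

Let $L_K(E')$ and $L_K(F')$ be purely infinite simple with isomorphic $K_0$-groups. If these groups are infinite, then $d(E') = d(F') = 0$ and Theorem~\ref{ALPS-thm}(1) applies. So suppose that they are isomorphic to $T := \bigoplus_i \Z/m_i\Z$, with each $m_i \geq 1$.

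Form an irreducible graph $E^+$ as follows. For each $a \in E^0$, add a vertex $a'$ with one loop, one edge from $a$ to $a'$, and one edge from $a'$ to $a$. Then fix $a_0 \in E^0$, and for each $i$ add a vertex $x_i$ with $m_i + 1$ loops and with one edge in each direction between $a_0$ and $x_i$. In $K_0(L_K(E^+))$ the relation at $a'$ says that $[a] = 0$, the relation at $a$ eliminates $[a']$, and the relation at $x_i$ becomes $m_i[x_i] = 0$. Thus $K_0(L_K(E^+)) \cong T$.

Proposition~\ref{enlarge-prop} gives a graph $F^+$ such that $L_K(F^+)$ is Morita equivalent to $L_K(E^+)$ and $d(F^+) = -d(E^+)$. Both algebras are purely infinite simple with $K_0$-group $T$, and the two determinants are $|T|$ and $-|T|$ in some order. By Theorem~\ref{ALPS-thm}(1), each of $L_K(E')$ and $L_K(F')$ is Morita equivalent to one of these two algebras. Hence they are Morita equivalent to each other, and (3) holds.
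\end{proof}

\begin{corollary} \label{field-cor}
For an algebraically closed field, the answer to the algebraic Kirchberg-Phillips question depends only on the characteristic. If the answer is positive over some field, then it is positive over some finite field.
\end{corollary}

\begin{proof}
By Theorem~\ref{dichotomy-thm} we need only consider the statement $L_2 \cong L_{2-}$. By Lemma~\ref{center-lem}, a ring isomorphism becomes $K$-linear after twisting the coefficients by an automorphism of $K$. Both algebras are finitely presented, so a linear isomorphism and its inverse are defined over a finitely generated subring $R \subseteq K$. Such a ring has a homomorphism to a finite field, and a homomorphism to every algebraically closed field of the same characteristic as $K$. Extend scalars along these homomorphisms, using \cite[Theorem~8.1]{Tom}.
\end{proof}

\begin{remark}
For Cuntz-Krieger algebras, the reduction of the classification problem to the single isomorphism $\mathcal{O}_2 \cong \mathcal{O}_{2-}$ is due to Cuntz, and R\o rdam proved that this isomorphism exists; see \cite{Ror}. An algebraic version of Cuntz's argument appears in \cite[\S 2]{ALPS}, under an additional hypothesis on the isomorphism $L_2 \cong L_{2-}$. Theorem~\ref{dichotomy-thm} requires no such hypothesis, and it also shows that if $L_2 \not\cong L_{2-}$, then $d$ is an invariant in every purely infinite simple case.

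In \cite[\S 8]{Tom} Tomforde asks, in effect, why so many properties of $L_K(E)$ do not depend on $K$. For the classification of purely infinite simple Leavitt path algebras of finite graphs, Theorem~\ref{dichotomy-thm} shows that the field can enter only through the truth of the one statement $L_2 \cong L_{2-}$. By Corollary~\ref{classify-cor}, it does not enter at all if the Cartan determinant conjecture is true.
\end{remark}

\end{document}
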